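\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pps}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
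\newcommand{\tM}{\widetilde{M}}
\newcommand{\frk}[1]{\mathfrak{#1}}

\title[Kanai's conjecture in high dimensions]{Kanai's conjecture for frame flows in all but finitely many dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Kanai's conjecture in every dimension $n \geq 33$: a closed negatively curved $n$-manifold is locally symmetric as soon as the flow, stable and unstable directions of its frame flow span a $\mathcal{C}^1$ distribution. Neither pinching nor ergodicity is assumed. The proof solves a twistor equation with continuous coefficients on the space of geodesics, and uses its solutions to realize the fundamental group as a real, complex or quaternionic hyperbolic lattice. It applies to every compact extension of the geodesic flow whose holonomy algebra has a large classical factor.
\end{abstract}

\maketitle

\section{Introduction}

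\subsection{Context}

Let $M$ be a closed manifold of dimension $n \geq 3$ with negative sectional curvature. By theorems of Benoist--Foulon--Labourie \cite{BFL} and Besson--Courtois--Gallot \cite{BCG}, the stable and unstable bundles $E_s, E_u$ of its geodesic flow $\phi_t$ are smooth only if $M$ is locally symmetric. Their sum carries no such information, since it is the kernel of the Liouville form.

The situation is different for the frame flow, which is a partially hyperbolic extension of $\phi_t$ to the principal bundle $FM \to SM$. Here the sum
$$\cH = \R X^{FM} \oplus E_s^{FM} \oplus E_u^{FM}$$
is the horizontal space of a principal connection, called the \emph{dynamical connection}. It is real analytic when $M$ is locally symmetric, and a priori only H\"older continuous otherwise. Kanai \cite{Kan} proposed the following, which we state as in \cite{Bea}.

\begin{conj}[Kanai] \label{conj}
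Only locally symmetric manifolds have a dynamical connection of class $\mathcal{C}^1$.
\end{conj}

Kanai treated strictly $1/4$-pinched $3$-manifolds with $\cH$ of class $\mathcal{C}^2$. Beaufort \cite{Bea} showed that a $\delta$-pinched manifold, $\delta > 1/4$, with $\cH$ of class $\mathcal{C}^{1/\sqrt{\delta}}$ has constant curvature, provided that $n \neq 4, 8$ and, for even $n$, that the frame flow is ergodic. By a recent preprint of Zhang and Zhang \cite{ZZ}, ergodicity follows from the pinching. These results ask for more than one derivative in variable curvature. They also use the pinching in an essential way, to define holonomies on $E_u$, and it excludes all the symmetric spaces of nonconstant curvature.

\subsection{Main result}

We prove the conjecture, exactly as stated, in all high dimensions.

\begin{thm} \label{thm_main}
Let $M$ be a closed negatively curved manifold of dimension $n \geq 33$. If $\cH$ is $\mathcal{C}^1$, then $M$ is homothetic to a real, complex or quaternionic hyperbolic manifold.
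\end{thm}

An invariant principal subbundle of $FM$ is tangent to $\cH$, and its dynamical connection has the same regularity. Theorem \ref{thm_main} therefore also settles, in these dimensions, the analogous question raised in \cite{Bea} for unitary and quaternionic frame flows.

\subsection{Generalization}

Let $\K$ be the field of real numbers, complex numbers or quaternions, and let $\mu = \dim_\R \K$. We write $\frk{s}(k, \K)$ for $\frk{so}(k)$, $\frk{su}(k)$ or $\frk{sp}(k)$ respectively. Theorem \ref{thm_main} follows from the topology of the spheres $S_xM$ and the next result.

\begin{thm} \label{thm_general}
Let $M$ be a closed negatively curved $n$-manifold. Consider a smooth principal extension of its geodesic flow, with compact structure group and $\mathcal{C}^1$ dynamical connection. Assume that the holonomy algebra of this connection has an ideal $\frk{s} \cong \frk{s}(k, \K)$, where
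\begin{equation} \label{eq:large}
k \geq 5, \qquad \mu k \geq 10, \qquad 2\mu k > n - 1.
\end{equation}
Then $\tM$ is homothetic to the hyperbolic space of dimension $k+1$ over $\K$.
\end{thm}

This should be compared with the result of \cite{Bea} on ergodic extensions of pinched geodesic flows by simple groups of dimension at least $\dim \SO(n-1)$.

\subsection{Strategy of proof}

As in \cite{Kan, Bea}, we view the curvature as a family of endomorphisms of $E_u$. Transitivity of the flow forces its $\frk{s}$-component to have the same algebraic form as on a hyperbolic space over $\K$. This gives a conformal structure on a subbundle of $E_u$. The difficulty is that the curvature may have a kernel. This kernel is only continuous, and nothing is known about its expansion rates.

We work transversally to the kernel, by analysis. The algebraic form of the curvature is a Gauss equation. For smooth data of large rank, the Gauss equation implies the Codazzi and Ricci equations, by a classical argument of Thomas \cite{Tho} and Allendoerfer \cite{All}. We give a version of that argument which never differentiates the curvature. It shows that a twistor equation on the space of geodesics has $k+2$ independent solutions. The fundamental group acts on them and preserves a Hermitian form of signature $(k+1, 1)$.

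We then follow horizontal paths on the boundary, in the spirit of Mostow \cite{Mos} and Pansu \cite{Pan}. They show that this action defines a lattice whose marked length spectrum is proportional to that of $M$. A theorem of Hamenst\"adt \cite{Ham} ends the proof.

\subsection{Possible generalizations}

We do not settle Conjecture \ref{conj} for all $n \leq 32$, although Theorem \ref{thm_general} still applies for $n \geq 11$ when the holonomy is large enough. Our topological argument does not exclude spin representations and exceptional groups in this range. The Cayley plane is such an example, and it does not satisfy our Gauss equation. When $n = 4$ or $8$, topology does not even exclude an Abelian holonomy algebra.

\subsection{Organization of the paper}

Section \ref{sec:background} contains standard facts and the topological input. Section \ref{sec:curvature} determines the curvature. Section \ref{sec:twistor} solves the twistor equation and constructs the representation. Both theorems are proved in Section \ref{sec:proof}.

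\bigskip

\paragraph{\textbf{Conventions and notations}} Manifolds are connected and Riemannian metrics are smooth. We set $m = n-1$ and $\Gamma = \pi_1(M)$. Scalars act on $V = \K^k$ on the right, and $x^*$ is the conjugate transpose of $x$. The algebra $\frk{u}(V)$ of skew-Hermitian matrices carries the inner product $(a, b) = \frac12 \re \tr(a^*b)$. It is equal to $\frk{s}(k, \K)$ unless $\K = \C$. We fix an exponent $2m < p < \infty$ and write $\Vert \cdot \Vert_j$ for the norm of $W^{j, p}$, $j \in \mathbb{Z}$.

\section{Background} \label{sec:background}

\subsection{Geodesic flows in negative curvature}

Let $\lambda$ be the Liouville form. Its differential pairs $E_u$ and $E_s$ nondegenerately. The space of oriented geodesics $\cG = S\tM/\R$ is a smooth $2m$-manifold, homotopy equivalent to $S^m$, with $T\cG = E_u \oplus E_s$. The endpoints $(v^-, v^+)$ of a vector $v$ identify $\cG$ with the set of pairs $(\eta, \xi)$ of distinct points of $\partial\tM$. Fixing $\eta$ gives an unstable leaf $L^u(\eta)$, and fixing $\xi$ gives a stable leaf $L^s(\xi)$. The leaves are smooth and contractible, they vary continuously in the $\mathcal{C}^1$ topology, and both foliations are absolutely continuous \cite[Appendix]{Bal}. The strong leaves $W^u(v)$, $W^s(v)$ in $S\tM$ project diffeomorphically onto $L^u(v^-)$, $L^s(v^+)$. We denote their exponential maps by $\exp^u_v$, $\exp^s_v$.

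The \emph{cross ratio} is defined in terms of Gromov products by
$$c_M(\xi, \xi'; \eta, \eta') = 2\big[(\xi|\eta') + (\xi'|\eta) - (\xi|\eta) - (\xi'|\eta')\big].$$
It is additive in $(\xi, \xi')$ and in $(\eta, \eta')$. Up to a fixed sign, it is the $d\lambda$-area of the \emph{rectangle}
$$(\eta, \xi) \to (\eta, \xi') \to (\eta', \xi') \to (\eta', \xi) \to (\eta, \xi)$$
whose sides run in leaves \cite{Ota}. Let $(\eta, \xi) = (v^-, v^+)$, $\xi' = (\exp^u_v Y)^+$ and $\eta' = (\exp^s_v Z)^-$, with $|Y|, |Z| = O(r)$. Since $E_u$ and $E_s$ are continuous, the rectangle is close to the parallelogram spanned by $Y, Z$. Hence, uniformly in $v$,
\begin{equation} \label{eq:area}
c_M(\xi, \xi'; \eta, \eta') = \pm\, d\lambda(Y, Z) + o(r^2).
\end{equation}

We shall use the following result, whose proof relies on \cite{BCG}.

\begin{thm}[{\cite{Ham}}] \label{thm_mls}
A closed negatively curved manifold with the same marked length spectrum as a closed negatively curved locally symmetric manifold is isometric to it.
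\end{thm}

\subsection{Extensions of flows} \label{sec:ext}

Let $P \to SM$ be a principal bundle with compact structure group, and let $\Phi_t$ be a smooth flow on $P$ which covers $\phi_t$ and commutes with the group. Its dynamical connection is defined as for $FM$. We assume from now on that it is $\mathcal{C}^1$. Its curvature is then continuous and flow-invariant. It vanishes on the flow direction, on $E_u \times E_u$ and on $E_s \times E_s$, see \cite[Section 4.1]{Bea}.

By \cite{Bri, Lef}, there is a smooth invariant principal subbundle $Q \subset P$, with compact structure group $H$, on which $\Phi_t$ is ergodic for a smooth volume. In particular $\Phi_t$ has a dense orbit in $Q$. The connection restricts to $Q$. As $n \geq 3$, the quotient of $Q$ by the identity component of $H$ is the unit tangent bundle of a finite cover of $M$. We pass to this cover, so that $H$ is connected. The \emph{holonomy algebra} is the ideal $\frk{d} \subset \frk{h}$ spanned by the values of the curvature on $Q$.

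\subsection{Reductions of the frame bundle of the spheres}

Write $n = 2^{4a+b}(2c+1)$ with $0 \leq b \leq 3$, and put
$$j = 8a + 2^b, \qquad N = n - j.$$
Adams \cite{Ada} proved that $S^m$ has no $j$ pointwise independent vector fields. For $n \geq 33$ we have $N \geq 32$ and $j \leq N/4$.

\begin{pps} \label{pps_sphere}
Let $n \geq 33$. If the frame bundle of $S^m$ reduces to a compact connected subgroup of $\SO(m)$, then the Lie algebra of this subgroup has an ideal $\frk{s}(k, \K)$ with $\mu k \geq N$.
\end{pps}

Results of this kind are due to Leonard \cite{Leo} and \v{C}adek--Crabb \cite{CC}, and were applied to frame flows in \cite{CLMS}. We need one that covers all groups, so we give a proof. It refines the dimension count of \cite{CC}.

\begin{lem} \label{lem_orbit}
Let $S$ be a compact connected Lie group acting orthogonally on $\R^m$. Suppose that all the vectors of some $j$-dimensional subspace have orbits of dimension at most $m-j-1$. Then $S \to \SO(m)$ is homotopic to a map into $\SO(m-j)$.
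\end{lem}

\begin{proof}
Let $e : \R^j \to \R^m$ parametrize the subspace. For each $x \in S^{j-1}$, the cone $-\R_{\geq 0}\, S e(x)$ has codimension at least $j$. The linear maps $e' : \R^j \to \R^m$ sending some $x$ into its cone therefore form a semialgebraic set of positive codimension. Choose $e'$ outside this set. Then $(1-t) g e + t e'$ is injective for all $g \in S$ and $t \in [0,1]$. So the map from $S$ to the Stiefel manifold $\SO(m)/\SO(m-j)$ is null-homotopic, and we lift the homotopy.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pps_sphere}]
By Adams's theorem, the clutching class of the frame bundle is not in the image of $\pi_{m-1}(\SO(m-j)) \to \pi_{m-1}(\SO(m))$. Tori do not contribute to $\pi_{m-1}$, and pointwise products of maps induce sums. So there are a simple factor $S$ and an irreducible summand $U$ of the $S$-module $\R^m$ such that $S \to \SO(U) \subset \SO(m)$ cannot be deformed into $\SO(m-j)$. Put $u = \dim U$. Then $N \leq u < n$.

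Call a subspace $A \subset U$ \emph{thin} if $\dim A \geq u - N + 1$ and all its vectors have orbits of dimension at most $N-2$. Lemma \ref{lem_orbit}, applied to $A \oplus U^\perp$, shows that there is no thin subspace. In particular
$$\dim S \geq N - 1 \geq 31, \qquad 32 \leq u \leq \tfrac54 N - 1 \leq \tfrac14(5 \dim S + 1).$$
By the Weyl dimension formula, $U$ is either a standard module $\K^k$, as desired, or belongs to one of the following three lists.

\smallskip

\textbf{Matrices.} Here $S$ is classical and $U$ consists of the symmetric, skew-symmetric, Hermitian or skew-Hermitian $k \times k$ matrices over $\K$, traceless where appropriate. Thus $\mu k(k-1)/2 \leq u \leq \mu k(k+1)/2$. Let $A$ consist of those with zero diagonal which are supported on the first row and column. We have $\dim A = \mu(k-1) \geq 8$. Each element of $A$ is fixed by the stabilizer of an orthonormal $2$-frame, so its orbit has dimension at most $2\mu k - \mu - 2$.

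This is at most $N - 2$. Indeed, $N > \frac45 u \geq 2\mu k$ if $k \geq 6$, while $N \geq 32$ for $\Sp(4)$ and $N \geq 39$ for $\Sp(5)$. Moreover $u - N + 1 \leq j$, so $A$ is thin if $\dim A \geq j$. If $\dim A < j$, then $j \geq 9$ and $N \leq u \leq j(j+1)/2$. This leaves $\K = \R$ and
$$(n, k, u) = (48, 9, 44),\ (64, 10, 54),\ (64, 11, 55),\ (128, 15, 119),\ (128, 16, 120).$$
In these cases $u - N + 1 \leq k - 1$, so $A$ is thin again.

\smallskip

\textbf{Modules excluded by their dimension.} These are the spin modules with $u = 32, 64, 128$, the module of $E_7$ with $u = 112$, and the fundamental modules of $\SU(6)$ and $\Sp(4)$ with $u = 40$ and $42$. For $u \in \{32, 64, 112, 128\}$, the inequality $n > u$ gives $N \geq u$. As $S$ is not transitive on the unit sphere, every line is thin. For $u = 40, 42$ it gives $N \geq 39 > \dim S + 1$, a contradiction.

\smallskip

\textbf{Remaining modules.} The table lists them, with the lower bound on $N$ given by $n > u$, a thin subspace, and a bound on the dimension of its orbits.
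\[
\begin{array}{c|c|c|c|c|c}
S & u & N \geq & A & \dim A & \text{orbits} \\ \hline
\SU(8) & 70 & 64 & \text{fixed space of a circle} & 36 & 62 \\
F_4 & 52 & 48 & \frk{su}(3) & 8 & 42 \\
E_6 & 54 & 48 & \C^6 & 12 & 33 \\
E_6 & 78 & 71 & \frk{su}(3) & 8 & 68 \\
E_7 & 133 & 128 & \frk{su}(3) & 8 & 123 \\
E_8 & 248 & 239 & \frk{g}_2 & 14 & 196
\end{array}
\]
The circle is $\mathrm{diag}(zI_4, z^{-1}I_4)$, acting on the real form of $\Lambda^4\C^8$. The space $\C^6$ lies in the cone of highest weight vectors of $\C^{27}$, which has complex dimension $17$. The adjoint modules use the commuting pairs $\frk{su}(3) \oplus \frk{su}(3) \subset \frk{f}_4 \subset \frk{e}_6 \subset \frk{e}_7$ and $\frk{g}_2 \oplus \frk{f}_4 \subset \frk{e}_8$.
\end{proof}

\subsection{Differential forms of low regularity}

Exterior derivatives are taken in the sense of distributions. Suppose that $\Psi$ and $d\Psi$ are continuous. By mollification, the Leibniz rule holds for $\Psi \wedge \alpha$ whenever $\alpha, d\alpha \in L^p$, and $d$ commutes with restricting $\Psi$ to a smooth submanifold. In the same way, a $\mathcal{C}^1$ connection satisfies the Bianchi identity. So every equivariant polynomial in its curvature is covariantly closed.

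On the unit ball $B$ we use the regularized Poincar\'e operator $R$ of \cite{CM}. It lowers degrees by one and is bounded from $W^{i,p}(B)$ to $W^{i+1,p}(B)$ for every $i \in \mathbb{Z}$. It satisfies $dR + Rd = I$ in positive degree, and $w - R\,dw$ is constant for every function $w$.

\section{The curvature morphism} \label{sec:curvature}

From here until the last proof we work under the assumptions of Theorem \ref{thm_general}. We denote by $\omega$ the $\frk{s}$-component of the curvature on $Q$, which is not identically zero.

Let $S$ be $\SO(k)$, $\SU(k)$ or $\Sp(k)$. The action of $H$ on $\frk{s}$ maps $H$ to the adjoint group of $S$. So $Q$ induces a $\Gamma$-equivariant bundle over $\cG$ for this adjoint group, with an invariant $\mathcal{C}^1$ connection. Since $\cG$ is $2$-connected, it lifts to an $S$-bundle. Let $\cV \to \cG$ be the associated Hermitian bundle with fiber $V = \K^k$. Each element of $\Gamma$ lifts to $\cV$, uniquely up to the center of $S$.

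\subsection{The Gauss equation}

\begin{pps} \label{pps_gauss}
There are a constant $\nu \in \K^*$, continuous invariant subbundles $E^1_u \subset E_u$ and $E^1_s \subset E_s$, and locally on $\cG$ continuous $\cV$-valued $1$-forms $\beta^\pm$, with the following properties.
\begin{enumerate}
\item $\beta^+$ vanishes on $E_s$ and maps $E_u^1$ isomorphically onto $\cV$. Likewise $\beta^-$ vanishes on $E_u$ and maps $E_s^1$ isomorphically onto $\cV$.
\item $\omega$ is the orthogonal projection to $\frk{s}$ of the $\frk{u}(V)$-valued form
$$\Lambda = \beta^+ \wedge (\beta^-)^* + \beta^- \wedge (\beta^+)^*.$$
\item $d\lambda(Y, Z) = \re\big(\beta^-(Z)^* \beta^+(Y)\, \nu\big)$ for $Y \in E_u^1$ and $Z \in E_s$.
\end{enumerate}
The local pairs, and their images under $\Gamma$, differ by substitutions $(\beta^+, \beta^-) \mapsto (\beta^+ c, \beta^- \bar{c}^{-1})$ with $c$ valued in $\K^*$.
\end{pps}

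\begin{proof}
\textbf{Step 1:} Equivariance. Following \cite{Bea}, define $F_q : \frk{s} \to \End(E_u)$ for $q \in Q$ by
$$(\omega_q(Y, Z), a) = d\lambda(F_q(a) Y, Z), \qquad Y \in E_u,\ Z \in E_s.$$
Each $F_q$ determines a $\GL_m(\R)$-orbit in $\Hom(\frk{s}, \frk{gl}_m(\R))$. This orbit is constant along the flow, and $F_{qh} = F_q \circ \Ad_h$ for $h \in H$. Choose $q_0$ with a dense trajectory and let $\mathcal{O}$ be the corresponding orbit. By continuity, every $F_q$ belongs to $\overline{\mathcal{O}}$. The point $q_0 h$ also has a dense trajectory, so $\mathcal{O} \circ \Ad_h$ has the same closure as $\mathcal{O}$. Orbits of real algebraic groups are open in their closure. Hence $\mathcal{O} \circ \Ad_h = \mathcal{O}$.

Let $f \in \mathcal{O}$, so that $f \neq 0$. We have shown that the Lie group of pairs $(h, g)$ with $f \circ \Ad_h = g f g^{-1}$ maps onto $H$. By Levi's theorem there is a representation $\pi : \frk{s} \to \frk{gl}_m(\R)$ with
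$$[\pi(b), f(a)] = f([b, a]).$$
It is nontrivial because $\frk{s} = [\frk{s}, \frk{s}]$.

\smallskip

\textbf{Step 2:} The orbit. By \eqref{eq:large}, every nontrivial irreducible real $\frk{s}$-module other than $V$ has dimension at least $2\mu k > m$. So $\R^m$ is the sum of $V$ and a trivial module. The adjoint module occurs in $\End(\R^m)$ exactly $\mu$ times, all inside $\End_\R(V)$. Therefore $f(a)$ vanishes on the trivial module, and
$$f(a)x = -a x \nu^{-1}, \qquad x \in V,$$
for some $\nu \in \K^*$. These matrices are normal. So $f$ is a minimal vector, and $\mathcal{O}$ is closed by \cite{RS}. Thus $F_q \in \mathcal{O}$ for \emph{every} $q$.

\smallskip

\textbf{Step 3:} The forms. Along a local section of the $S$-bundle, choose continuous identifications $E_u \cong \R^m$ taking $F$ to $f$. Let $E_u^1$ correspond to $V$, and let $\beta^+$ be the projection to $V$. Formula (3) then defines $\beta^-$. Let $E_s^1$ be the annihilator of $E_u \cap \ker \beta^+$ for $d\lambda$. With $x = \beta^+(Y)$ and $y = \beta^-(Z)$ we obtain
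$$(\omega(Y, Z), a) = -\re(y^* a x) = (xy^* - yx^*, a),$$
which is (2).

Finally, $[f(a), f(b)]x = -f([a,b])x\,\nu^{-1}$. So an automorphism commuting with $f(\frk{s})$ commutes on $V$ with multiplication by $\nu$, hence with $\frk{s}$. It is therefore multiplication by a scalar $c$ commuting with $\nu$. This gives the last assertion.
\end{proof}

\subsection{Algebraic consequences}

For a $\K^2$-valued form $\psi = (\psi_+, \psi_-)$ we write $\beta \wedge \psi = \beta^+ \wedge \psi_+ + \beta^- \wedge \psi_-$. We cannot differentiate $\beta$. The purpose of the next lemma is to recognize the forms $\beta \wedge \psi$ using $\omega$ alone.

Let $\mathcal{A} \subset \frk{s}$ be the set of matrices of rank two over $\K$. Their kernels are all the subspaces of $V$ of codimension two. For $a \in \mathcal{A}$, the real $2$-form $(\omega, a)$ has kernel
$$T_a = \{ Y \in T\cG : a\beta^+(Y) = a\beta^-(Y) = 0 \},$$
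of codimension $4\mu$. Its top power $\Psi_a = (\omega, a)^{2\mu}$ is decomposable, and $\Psi_a \wedge \alpha = 0$ if and only if $\alpha$ vanishes on $T_a$. For a $\cV$-valued form $\alpha$, put
$$\cL\alpha = (\Psi_a \wedge a\alpha)_{a \in \mathcal{A}}.$$
This expression is polynomial in $a$ and equivariant. So it is a form with values in an associated bundle of finite rank.

\begin{lem} \label{lem_algebra}
The following hold at every point of $\cG$.
\begin{enumerate}
\item The map $\psi \mapsto \beta \wedge \psi$ is injective on forms of degree at most $2$. So is $\psi_+ \mapsto \beta^+ \wedge \psi_+$ for forms on $E_u$.
\item $\cL(\beta \wedge \psi) = 0$ for all $\psi$. Conversely, a $2$-form $\alpha$ with $\cL\alpha = 0$ is of the form $\beta \wedge \psi$.
\item A real $3$-form $\alpha$ with $\Psi_a \wedge \alpha = 0$ for all $a \in \mathcal{A}$ is zero.
\end{enumerate}
\end{lem}

\begin{proof}
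Use $\beta^\pm$ to write the tangent space as $V^+ \oplus V^- \oplus K$, where $V^\pm$ are copies of $V$ and $K$ is the common kernel. We test forms on vectors lying in one summand. Each such vector has an image in $V$, which is zero for $K$.

For (1), evaluate $\beta \wedge \psi$ on $\deg\psi$ given vectors and on one more vector $x \in V^\pm$ independent of their images. Modulo the span of these images, the result is $x$ times the value of $\psi_\pm$. For (3), any three test vectors lie in some $T_a$, because $k \geq 5$.

The first part of (2) is clear. If $\cL\alpha = 0$, the value of $\alpha$ on two test vectors lies in every subspace of codimension two containing their images. So it lies in the span of the images. We use two elementary facts.

(a) \emph{If $g$ is an $\R$-linear endomorphism of a $\K$-space of dimension at least two, and $g(x) \in x\K$ for all $x$, then $g(x) = xc$ for a constant $c$.} To see this, compare the scalars attached to $x$, $y$ and $x + y$ for independent $x, y$.

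(b) \emph{If $b : V \times V \to V$ is $\R$-bilinear and $b(x,y) \in x\K + y\K$, then $b(x, y) = x g(y) + y g'(x)$ with $g, g' : V \to \K$ unique and $\R$-linear.} Indeed, (a) applied to $V/y\K$ gives $b(x, y) \equiv x g(y)$ modulo $y\K$. Testing with $x$ independent of $y$ and $y'$ shows that $g$ is linear. Then apply (a) to $y \mapsto b(x, y) - x g(y)$.

Now apply (b) on $V^+ \times V^-$, and on $V^+ \times V^+$ and $V^- \times V^-$, where skew-symmetry gives $g' = -g$. Apply (a) on $V^\pm \times K$. This defines $\psi_\pm$ on each summand. Since $\alpha$ vanishes on $K \times K$, we get $\alpha = \beta \wedge \psi$.
\end{proof}

\subsection{Removing the trace}

We often use the following \emph{blow-up}. Take a small coordinate ball of radius $r$ in $\cG$, trivialize the bundles, and dilate the ball to the unit ball $B$. Divide $\beta^\pm$ by $r$ and $\Psi_a$ by $r^{4\mu}$. An index $0$ denotes coefficients frozen at the center. Then $\beta - \beta_0$, $\cL - \cL_0$ and the connection form are bounded by a number $\varepsilon$ which tends to zero with $r$, locally uniformly in the center. Constants $C$ do not depend on $r$.

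\begin{lem} \label{lem_trace}
The bundle $\cV$ has a continuous Hermitian connection $D$ with curvature $\Lambda$, such that $D\cL\alpha = \cL D\alpha$ whenever $\alpha, D\alpha \in L^p_{\mathrm{loc}}$. Every element of $\Gamma$ lifts to a $\mathcal{C}^1$ unitary automorphism of $(\cV, D)$, uniquely up to a central unit of $\K$.
\end{lem}

\begin{proof}
If $\K \neq \C$ then $\omega = \Lambda$, and we take the given connection. The commutation with $\cL$ follows from the Bianchi identity.

If $\K = \C$, write $\Lambda = \omega + i\tau I$ with $\tau$ a continuous real $2$-form. We claim that $d\tau = 0$. Since $a\Lambda$ vanishes on $T_a$,
$$\tr(a^2)\, \Psi_a \wedge \tau = i\, \Psi_a \wedge \tr(a^2 \omega).$$
Put $\Psi = (\tr(a^2)\Psi_a)_{a \in \mathcal{A}}$. Both $\Psi$ and $\Psi \wedge \tau$ are equivariant polynomials in $\omega$, so they are covariantly closed. In a blow-up, let $e = R\,d\tau = \tau - dR\tau \in L^p$. Then $\Psi \wedge e$ is covariantly closed as well, so $\Vert \Psi_0 \wedge de \Vert_{-1} \leq C\varepsilon \Vert e \Vert_0$. By Lemma \ref{lem_algebra}(3) and the identity $e = R\,de$,
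$$\Vert e \Vert_0 \leq C \Vert de \Vert_{-1} \leq C\varepsilon \Vert e \Vert_0.$$
Hence $e = 0$ for small $r$, which proves the claim.

Local primitives of $\tau$ can be taken in $W^{1,p} \subset \mathcal{C}^0$, and $H^2(\cG; \R) = 0$. So $\tau = d\vartheta$ for a continuous form $\vartheta$ on $\cG$. Add $i\vartheta$ to the connection. For $\gamma \in \Gamma$, the closed form $\gamma^*\vartheta - \vartheta$ is the differential of a $\mathcal{C}^1$ function, which we use to correct the lift of $\gamma$.
\end{proof}

Since $\Lambda$ vanishes on the leaves, $\cV$ has a parallel $\mathcal{C}^1$ unitary frame on every stable or unstable leaf.

\section{The twistor equation} \label{sec:twistor}

\subsection{Existence of solutions}

Let $\cS$ be the $\K$-space of sections $s \in W^{1,p}_{\mathrm{loc}}(\cG, \cV)$ which locally satisfy
\begin{equation} \label{eq:twistor}
Ds = \beta^+ w_+ + \beta^- w_-
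\end{equation}
for some $\K$-valued functions $w_\pm \in L^p$. These sections are continuous, and the lifts of $\Gamma$ act on $\cS$. In a blow-up, let $\cS_0$ be the space of affine maps $Y \mapsto x + \beta_0^+(Y) w_+ + \beta_0^-(Y) w_-$, with constants $x \in V$ and $w_\pm \in \K$.

\begin{pps} \label{pps_twistor}
We have $\dim_\K \cS = k + 2$. In every sufficiently small blow-up there is an $\R$-linear isomorphism $J : \cS \to \cS_0$ such that
$$\sup_B |s - Js| \leq C\varepsilon \sup_B |Js|.$$
\end{pps}

\begin{proof}
Work in a blow-up. Fix a complement $\mathcal{E}$ of $\beta_0\K^2$ in the space of $V$-valued linear forms. Let $\cD s$ be the projection of $Ds$ to $\mathcal{E}$ along $\beta\K^2$, so that \eqref{eq:twistor} reads $\cD s = 0$. Let $\cD_0 s$ be the projection of $ds$ along $\beta_0\K^2$. If $ds = \beta_0 w$, then $\beta_0 \wedge dw = 0$, so $w$ is constant by Lemma \ref{lem_algebra}(1). Thus $\ker \cD_0 = \cS_0$.

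\smallskip

\textbf{Step 1:} Constant coefficients. We construct a bounded operator $\cP : L^p(B, \mathcal{E}) \to W^{1,p}(B, V)$ such that
\begin{equation} \label{eq:homotopy}
\Vert e - \cD_0\cP e \Vert_0 \leq C \Vert \cL_0\, de \Vert_{-1}.
\end{equation}
As for other complexes of finite type \cite{AH}, we reduce to the de Rham complex. Put $E = \Vert \cL_0\, de \Vert_{-1}$. By Lemma \ref{lem_algebra}(2), we can write
$$de = \beta_0 \wedge \psi + e', \qquad \Vert e' \Vert_{-1} \leq CE,$$
where $\psi$ and $e'$ are obtained from $de$ by constant linear maps. Differentiating gives $\beta_0 \wedge d\psi = de'$. So $\Vert d\psi \Vert_{-2} \leq CE$ by Lemma \ref{lem_algebra}(1). The form $\alpha = e + \beta_0 R\psi$ belongs to $L^p$ and satisfies
$$d\alpha = e' + \beta_0 \wedge R\,d\psi, \qquad \Vert d\alpha \Vert_{-1} \leq CE.$$
Define $\cP e = R\alpha$. Then $d\cP e = e + \beta_0 R\psi - R\,d\alpha$, which gives \eqref{eq:homotopy}.

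If $e = \cD_0 s$, then $\cL_0 e = \cL_0\, ds$ is closed. Hence \eqref{eq:homotopy} also gives $\cD_0\cP\cD_0 = \cD_0$.

\smallskip

\textbf{Step 2:} Perturbation. The operator $J = I + \cP(\cD - \cD_0)$ on $W^{1,p}(B, V)$ is within $C\varepsilon$ of the identity, and $\cD_0 J = \cD_0\cP\cD$. So $J$ maps solutions into $\cS_0$.

Conversely, suppose that $Js \in \cS_0$ and put $e = \cD s$, so that $\cD_0\cP e = 0$. The form $D(Ds) = \Lambda s$ is of the type $\beta \wedge \psi$. Lemmas \ref{lem_algebra}(2) and \ref{lem_trace} give
$$D(\cL e) = D(\cL\, Ds) = \cL(\Lambda s) = 0.$$
It follows that
$$\Vert \cL_0\, de \Vert_{-1} \leq \Vert d((\cL_0 - \cL)e) \Vert_{-1} + \Vert d(\cL e) \Vert_{-1} \leq C\varepsilon\Vert e \Vert_0.$$
By \eqref{eq:homotopy}, $e = 0$ when $\varepsilon$ is small. Thus $J$ is an isomorphism from the solutions in $W^{1,p}(B)$ onto $\cS_0$. The Sobolev embedding gives the stated estimate.

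\smallskip

\textbf{Step 3:} Globalization. By this estimate, a nonzero solution on a small ball cannot vanish on a ball inside it of at least half the radius. The restriction map is therefore injective, and it is bijective by equality of dimensions. Iterating, restriction between any two nested small balls is bijective. The solutions thus form a locally constant sheaf, which is constant because $\cG$ is simply connected.
\end{proof}

\subsection{Restriction to the leaves}

Trivialize $\cV$ on an unstable leaf by a parallel frame. A \emph{leafwise solution} is a $W^{1,p}$ function $s$ on a ball of this leaf with $ds = \beta^+ w$. Stable leaves are treated in the same way.

\begin{lem} \label{lem_leaf}
\begin{enumerate}
\item In a small blow-up inside a leaf, each leafwise solution determines linearly a constant $w_0 \in \K$ such that
$$\Vert w - w_0 \Vert_0 + \sup_{Y \in B} |s(Y) - s(0) - \beta_0^+(Y) w_0| \leq C\varepsilon |w_0|.$$
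In particular, leafwise solutions form a space of dimension at most $k+1$ over $\K$.
\item Elements of $\cS$ restrict to leafwise solutions on every leaf.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $\beta^+ w$ is closed, $\beta_0^+ \wedge dw = d((\beta^+ - \beta_0^+)w)$. So $\Vert dw \Vert_{-1} \leq C\varepsilon\Vert w \Vert_0$ by Lemma \ref{lem_algebra}(1). Take $w_0 = w - R\,dw$, absorb the error term and use the Sobolev embedding.

(2) By mollification and absolute continuity, this holds on almost every plaque of a foliation box. On these plaques, (1) bounds $\Vert w \Vert_0$ in terms of $\sup|s|$. Every plaque is a $\mathcal{C}^1$ limit of such plaques. The coefficients of $Ds = \beta^+ w$ are continuous, so the equation passes to weak limits.
\end{proof}

\subsection{The representation}

\begin{pps} \label{pps_rep}
The space $\cS$ carries a Hermitian form $\langle \cdot, \cdot \rangle$ of signature $(k+1, 1)$, invariant under the lifts of $\Gamma$. There is a continuous, injective, equivariant map $\ell$ from $\partial\tM$ to the set of null lines, with the following properties.
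\begin{enumerate}
\item The solutions vanishing on a plaque of $L^u(\xi)$, or of $L^s(\xi)$, form the line $\ell(\xi)$. Those which are parallel on it form the hyperplane $\ell(\xi)^\perp$.
\item Evaluation at $(\eta, \xi)$ is an isometry from $\ell(\eta)^\perp \cap \ell(\xi)^\perp$ onto the fiber of $\cV$.
\end{enumerate}
\end{pps}

\begin{proof}
\textbf{Step 1:} Flags. Restrict $\cS$ to a small plaque of $L^u(\eta)$. The image has dimension at least $k+1$ by Proposition \ref{pps_twistor}. By Lemma \ref{lem_leaf}, it has dimension exactly $k+1$ and contains all the parallel sections. So the solutions vanishing on the plaque form a line $\ell^u(\eta)$, and the parallel ones form a hyperplane $h^u(\eta)$. Shrinking the plaque does not change these dimensions. Hence both subspaces depend only on the leaf. They depend continuously on $\eta$, because the conditions defining them are closed. Define $\ell^s(\xi) \subset h^s(\xi)$ similarly.

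By Proposition \ref{pps_twistor}, a solution vanishing on both leaves through $(\eta, \xi)$ is zero. So $\ell^s(\xi) \not\subset h^u(\eta)$ and $\ell^u(\eta) \not\subset h^s(\xi)$. Therefore
\begin{equation} \label{eq:splitting}
\cS = \ell^s(\xi) \oplus \big(h^s(\xi) \cap h^u(\eta)\big) \oplus \ell^u(\eta).
\end{equation}
Evaluation at $(\eta, \xi)$ kills the two lines and is an isomorphism on the middle summand.

\smallskip

\textbf{Step 2:} The two flags agree. Let $\gamma \in \Gamma$ be nontrivial, with axis $z = (\gamma^-, \gamma^+)$ and lift $\hat\gamma$. Then $\hat\gamma$ preserves \eqref{eq:splitting} and is unitary on the middle summand. Let $s$ span $\ell^s(\gamma^+)$ and write $\hat\gamma s = sc$. Choose $z' \in L^u(\gamma^-)$ with $s(z') \neq 0$. Since $\gamma^i z' \to z$, we have $|c|^{-i}|s(z')| = |s(\gamma^i z')| \to 0$. So $|c| > 1$. Similarly $\hat\gamma$ contracts $\ell^u(\gamma^-)$.

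Thus $\ell^s(\gamma^+)$ and $h^s(\gamma^+)$ consist of the vectors whose backward iterates tend to zero, respectively stay bounded. The same argument for $\gamma^{-1}$ gives this description of $\ell^u(\gamma^+)$ and $h^u(\gamma^+)$. Attracting fixed points are dense. Hence $\ell^s = \ell^u =: \ell$ and $h^s = h^u =: h$, and $\ell$ is injective by \eqref{eq:splitting}.

A section in $\bigcap_\xi h(\xi)$ satisfies $Ds = 0$, so $\Lambda s = 0$ and $s = 0$. The equations of the hyperplanes $h(\xi)$ therefore span $\cS^*$. By continuity, they still do when finitely many $\xi$ are omitted.

\smallskip

\textbf{Step 3:} The Hermitian form. The inner product of two parallel sections is constant on a leaf. This defines semipositive forms $b^u_\xi$ and $b^s_\xi$ on $h(\xi)$, with kernel $\ell(\xi)$. For $\eta \neq \xi$ we have $b^u_\eta = b^s_\xi$ on $h(\eta) \cap h(\xi)$.

Two Hermitian forms which agree on three hyperplanes with independent equations are equal. Indeed, in a basis where these are coordinate hyperplanes, any two basis vectors lie in one of them. Now $b^u_\eta$ and $b^u_{\eta'}$ agree on $h(\eta) \cap h(\eta') \cap h(\xi)$ for all $\xi \neq \eta, \eta'$. So they agree on $h(\eta) \cap h(\eta')$.

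Choose a basis $(s_i)$ of $\cS$ whose coordinate hyperplanes are $h(\eta_1), \dots, h(\eta_{k+2})$. Set $\langle s_i, s_{i'} \rangle = b^u_{\eta_l}(s_i, s_{i'})$ for any $l \neq i, i'$. This is well defined. By the same remark, it restricts to $b^u_\eta$ on every $h(\eta)$. This property characterizes the form, which is therefore invariant.

The form is positive definite on the middle summand of \eqref{eq:splitting}. The orthogonal complement of that summand is the plane $\ell(\xi) \oplus \ell(\eta)$, spanned by two null lines. If the form vanished on this plane, it would have rank $k$, and its radical would equal $\ell(\xi) \oplus \ell(\eta)$ for all $(\eta, \xi)$. The elements of the radical would then vanish at every point, which is absurd. So the signature is $(k+1, 1)$, and $h = \ell^\perp$.
\end{proof}

Let $\X$ be the hyperbolic space of negative lines of $\cS$, with maximal curvature $-1$. We have obtained a representation $\rho : \Gamma \to \operatorname{Isom}(\X)$ and an equivariant embedding $\ell : \partial\tM \to \partial\X$. We use $\ell$ to regard $\partial\tM$ as a subset of $\partial\X$. In terms of null vectors, the cross ratio of $\X$ is
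$$c_\X(\xi, \xi'; \eta, \eta') = \log \frac{|\langle \xi, \eta \rangle|\, |\langle \xi', \eta' \rangle|}{|\langle \xi, \eta' \rangle|\, |\langle \xi', \eta \rangle|}.$$

\section{Proof of the main result} \label{sec:proof}

It remains to show that $\ell$ is onto and to compare $c_M$ with $c_\X$. The solutions of \eqref{eq:twistor} are not known to be Lipschitz, so we use their affine approximations at each scale. All the estimates below are uniform in $v \in S\tM$, by compactness of $SM$.

\subsection{Preparatory phase}

Since $\beta^+$ is defined up to a scalar, there is a continuous norm on $E_u^1$ over $SM$ for which it can be chosen isometric. We use such choices, with a uniform modulus of continuity. We also fix a continuous invariant norm on the line bundle $v \mapsto \ell(v^-)$ over $S\tM$.

Given $v$, choose $e_- \in \ell(v^-)$ of norm one and $e_+ \in \ell(v^+)$ with $\langle e_-, e_+ \rangle = 1$. Identify their orthogonal complement with the fiber $V$ of $\cV$. Every point of $\partial\X \setminus \{v^-\}$ has a unique representative
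$$\zeta = e_+ + x + e_- b, \qquad x \in V, \quad \re b = -\tfrac12|x|^2.$$
Write $t(\zeta_1, \zeta_2) = \im \langle \zeta_1, \zeta_2 \rangle$. The Cygan metric is
$$\delta_v(\zeta_1, \zeta_2) = |2\langle \zeta_1, \zeta_2 \rangle|^{1/2} = \big(|x_1 - x_2|^4 + 4|t(\zeta_1, \zeta_2)|^2\big)^{1/4}.$$
A direct computation gives
\begin{equation} \label{eq:cocycle}
t(\zeta_1, \zeta_3) = t(\zeta_1, \zeta_2) + t(\zeta_2, \zeta_3) - \im\big((x_2 - x_1)^*(x_3 - x_2)\big).
\end{equation}
Replacing $v$ by a vector $v'$ with the same backward endpoint multiplies all the representatives by one scalar. So $\delta_{v'}/\delta_v$ is a constant. It is bounded above and below when $d(v, v') \leq 1$, and tends to $1$ as $d(v, v') \to 0$.

Identify points of $W^u(v)$ with their forward endpoints. The coordinate $x$ becomes a function $x_v : W^u(v) \to V$. The solution $\zeta$ vanishes at the corresponding point of the leaf, and $e_-$ vanishes on the whole leaf. So $-x_v$ is the solution $e_+$, written in a parallel frame. It is constant on no plaque. Lemma \ref{lem_leaf} gives, as $r \to 0$,
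\begin{equation} \label{eq:linear}
x_v(\exp^u_v Y) = \beta^+(Y)\, w(v, r) + o\big(\sigma(v, r)\big) \quad \text{for } |Y| = O(r),
\end{equation}
where $w(v, r) \in \K^*$ and $\sigma(v, r) = r|w(v, r)|$. We take for $w(v, r)$ the scalar giving the best approximation in $L^2(\{|Y| \leq r\})$. Then $\sigma$ is continuous and $\Gamma$-invariant. Comparing \eqref{eq:linear} on overlapping balls, we get for each fixed $\theta > 0$
\begin{equation} \label{eq:doubling}
\sigma(v', \theta r) = (\theta + o(1))\, \sigma(v, r) \quad \text{if } v' \in W^u(v), \ d(v, v') = O(r).
\end{equation}

On stable leaves we use the representatives $\zeta' = e_- + y + e_+ b'$, and we write $\delta'_v$, $w'$, $\sigma'$ for the corresponding objects. The next three lemmas have stable versions with the same proofs.

\subsection{Horizontal paths}

A path in $W^u(v)$ is \emph{horizontal} if it is piecewise $\mathcal{C}^1$ and tangent to $E_u^1$.

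\begin{lem} \label{lem_holder}
A horizontal path of length $r \leq 1$ starting at $v$ has $\delta_v$-diameter $O(r^{3/4})$.
\end{lem}

\begin{proof}
Let $e^{\chi(v, T)}$ be the conformal factor of $d\phi_T$ on $E_u^1$, and let $e^{\chi_0(v, T)} = \delta_{\phi_T v}/\delta_v$. Both $\chi$ and $\chi_0$ are continuous additive cocycles. By \eqref{eq:linear} at $v$ and at $\phi_1 v$,
$$\chi_0(v, 1) - \chi(v, 1) = \log \sigma(\phi_1 v, r) - \log \sigma(v, r) + o(1).$$
For fixed $r$, the function $\log \sigma(\cdot, r)$ is bounded. Summing along orbits shows that $\chi_0(v, T) - \chi(v, T) = o(T)$ uniformly as $T \to \infty$. Since $\chi$ grows at least linearly, $\chi \leq \frac43\chi_0 + C$ for $T \geq 0$.

Let $T$ be the first time at which the image of the path has length one. For $v'$ on the path, $d(v, v') \leq 1$ and $d(\phi_T v, \phi_T v') \leq 1$. So $\chi_0(v', T) = \chi_0(v, T) + O(1)$, and hence $1 \leq C r e^{\frac43\chi_0(v, T)}$. The image has bounded $\delta_{\phi_T v}$-diameter. The path therefore has $\delta_v$-diameter at most $Ce^{-\chi_0(v, T)} \leq Cr^{3/4}$.
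\end{proof}

\begin{lem} \label{lem_segment}
Let $a \in V$ with $|a| \leq 1$. Let $\mathsf{c} : [0, r] \to W^u(v)$ be a horizontal path with $\beta^+(\dot{\mathsf{c}}) = a$, starting at distance $O(r)$ from $v$. With $w = w(v, r)$ and $\sigma = \sigma(v, r)$,
$$x_v(\mathsf{c}(r)) - x_v(\mathsf{c}(0)) = r a w + o(\sigma), \qquad t(\mathsf{c}(0), \mathsf{c}(r)) = o(\sigma^2).$$
\end{lem}

\begin{proof}
The first formula is \eqref{eq:linear}. For a dyadic subinterval $I$ of length $2^{-i}r$, put $\sigma_I = \sigma(\mathsf{c}(\min I), 2^{-i}r)$. By \eqref{eq:doubling}, $\sigma_I \leq C(3/5)^i\sigma$ for small $r$. By \eqref{eq:linear}, the increments of $x_v$ on the two halves of $I$ are $O(\sigma_I)$ and differ by $o(\sigma_I)$, uniformly in $i$. When $I$ is split in two, the last term of \eqref{eq:cocycle} is therefore $o(\sigma_I^2)$. After $l$ subdivisions, Lemma \ref{lem_holder} gives
$$|t(\mathsf{c}(0), \mathsf{c}(r))| \leq o(\sigma^2) \sum_{i < l} 2^i (3/5)^{2i} + C\, 2^l (2^{-l} r)^{3/2}.$$
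The series converges, and the last term tends to zero as $l \to \infty$.
\end{proof}

\begin{lem} \label{lem_ball}
Let $r$ be small and let $\zeta \in \partial\X$ satisfy $\delta_v(v^+, \zeta) \leq \sigma(v, r)$. Then $\zeta = (\exp^u_v Y)^+$ for a vector $Y$ with $|Y| = O(r)$ and $\operatorname{dist}(Y, E_u^1) = o(r)$.
\end{lem}

\begin{proof}
Let $x$ be the coordinate of $\zeta$ and $t = t(v^+, \zeta)$. Choose $u \in V$ of norm $\sigma$ and put $c = -t/(2\sigma^2)$. Consider five successive steps with vanishing $t$ and with increments
$$u, \quad uc, \quad -u, \quad -uc, \quad x.$$
All of them have norm at most $\sigma$. By \eqref{eq:cocycle}, they lead from $v^+$ to $\zeta$.

Write these increments as $r a_i w$. By Peano's theorem there is a horizontal path from $v$ made of five pieces with $\beta^+(\dot{\mathsf{c}}) = a_i$, each of duration $r$. It has length $O(r)$. By Lemma \ref{lem_segment} and \eqref{eq:cocycle}, its endpoint $v_1$ satisfies $\delta_v(v_1^+, \zeta) = o(\sigma)$.

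Fix $0 < \theta \leq 1/2$. For small $r$, \eqref{eq:doubling} gives $\delta_{v_1}(v_1^+, \zeta) \leq \sigma(v_1, \theta r)$. We repeat the construction from $v_1$ at scale $\theta r$, then at scale $\theta^2 r$, and so on. The endpoints converge to a point $\exp^u_v Y$ with forward endpoint $\zeta$. The first path ends within $o(r)$ of $\exp^u_v(E_u^1)$, by continuity of $E_u^1$. The other paths have total length $O(\theta r)$. As $\theta$ is arbitrary, the lemma follows.
\end{proof}

In particular, $\partial\tM$ is open in $\partial\X$. It is also closed, so $\ell$ is a homeomorphism. The action of $\Gamma$ on triples of distinct points of $\partial\X$ is thus faithful, properly discontinuous and cocompact. Hence \emph{$\rho$ is an isomorphism onto a torsion-free cocompact lattice.}

\subsection{Comparison of the cross ratios}

Consider a rectangle with $(\eta, \xi) = (v^-, v^+)$. Represent $\xi'$ by $\zeta = e_+ + x + e_- b$ and $\eta'$ by $\zeta' = e_- + y + e_+ b'$. We measure its size by
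$$\Delta = \delta_v(\xi, \xi')\, \delta'_v(\eta, \eta') = 2\left(\frac{|\langle \xi, \xi' \rangle|\, |\langle \eta, \eta' \rangle|}{|\langle \xi, \eta' \rangle|\, |\langle \xi', \eta \rangle|}\right)^{1/2},$$
which does not depend on the choice of $v$ on the geodesic. Since $\langle \zeta', \zeta \rangle = 1 + y^*x + \bar{b}'b$,
\begin{equation} \label{eq:model}
c_\X(\xi, \xi'; \eta, \eta') = \re(y^*x) + O(\Delta^2).
\end{equation}

\begin{lem} \label{lem_product}
We have $w(v, r)\, \overline{w'(v, r)} \to 1$ as $r \to 0$.
\end{lem}

\begin{proof}
We compute the holonomy of $D$ around a small rectangle in two ways. By Proposition \ref{pps_rep}, parallel transport along a leaf changes a vector by an element of the null line of that leaf. Write $\delta, \delta'$ for the two factors of $\Delta$. A unit vector $s \in V$ becomes in turn
\begin{align*}
s_1 &= s - e_- x^* s, && \\
s_2 &= s_1 - \zeta c, & c &= \langle \zeta', \zeta \rangle^{-1} \langle \zeta', s_1 \rangle = y^*s + O(\delta'\Delta), \\
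s_3 &= s_2 - \zeta' c', & c' &= \langle e_+, s_2 \rangle = -x^*s + O(\delta\Delta).
\end{align*}
The last side removes the component along $e_+$. So the holonomy is
$$I - (xy^* - yx^*) + O(\Delta^2).$$
For a rectangle as in \eqref{eq:area}, it is also $I - \Lambda(Y, Z) + o(r^2)$.

Take orthonormal vectors $a_1, a_2 \in V$. Let $\exp^u_v Y$ and $\exp^s_v Z$ be the endpoints of horizontal paths of duration $r$ with $\beta^+(\dot{\mathsf{c}}) = a_1$ and $\beta^-(\dot{\mathsf{c}}) = a_2$. Then $\Delta^2 = O(r^3)$ by Lemma \ref{lem_holder}. Compare the $(a_1, a_2)$ entries of the two expressions, using \eqref{eq:linear}. We obtain $r^2 w\bar{w}' + o(r^2|ww'|) = r^2 + o(r^2)$.
\end{proof}

An \emph{$\R$-circle} in $\partial\X$ is the set of null lines meeting a real $3$-dimensional subspace on which $\langle \cdot, \cdot \rangle$ is real, of signature $(2,1)$. Any two points lie on such a circle. If the four points defining a rectangle lie on one $\R$-circle, then $y^*x$ is real. This is clear when $e_\pm$ belong to the real subspace, and changing $e_\pm$ conjugates $y^*x$.

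\begin{pps} \label{pps_cross}
There is a constant $\kappa \in \R$ such that $c_M(\xi, \xi'; \eta, \eta') = \kappa\, c_\X(\xi, \xi'; \eta, \eta')$ whenever $[\xi, \xi']$ and $[\eta, \eta']$ are disjoint arcs of one $\R$-circle.
\end{pps}

\begin{proof}
Suppose first that $\Delta > 0$ is small, and put $r = 2\sqrt{\Delta}$. As $v$ runs through the geodesic $(\eta, \xi)$, the distance $\delta_v(\xi, \xi')$ goes from $0$ to $\infty$, while $\sigma(v, r)$ stays in a compact subset of $(0, \infty)$. Choose $v$ with $\delta_v(\xi, \xi') = \sigma(v, r)$. By Lemma \ref{lem_product},
$$\delta'_v(\eta, \eta') = \frac{r^2}{4\sigma(v, r)} \leq \sigma'(v, r).$$
Lemma \ref{lem_ball} shows that the rectangle is given by vectors $Y, Z$ of size $O(r)$, with $Y$ within $o(r)$ of $E_u^1$. Since $y^*x$ is real, \eqref{eq:linear} and Lemma \ref{lem_product} give
$$y^*x = w(y^*x)w^{-1} = \beta^-(Z)^*\beta^+(Y) + o(r^2).$$
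By Proposition \ref{pps_gauss}(3), $d\lambda(Y, Z) = \re(\nu)\, y^*x + o(r^2)$. Put $\kappa = \pm\re\nu$, with the sign of \eqref{eq:area}. Together with \eqref{eq:model}, this gives
$$c_M - \kappa\, c_\X = o(\Delta),$$
uniformly over such rectangles.

Now parametrize the $\R$-circle by an angle $\varphi$, so that the product of two of its null vectors is $\cos(\varphi - \varphi') - 1$. Divide each of the two arcs into $l$ equal parts. The $l^2$ rectangles so obtained have size $\Delta = O(l^{-2})$. Both cross ratios are additive. On the original rectangle we therefore have $c_M - \kappa\, c_\X = l^2\, o(l^{-2})$, and we let $l \to \infty$.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem \ref{thm_general}]
Let $\gamma \in \Gamma$ be nontrivial, with translation lengths $l_M(\gamma)$ on $\tM$ and $l_\X(\gamma)$ on $\X$. Choose an $\R$-circle through $\gamma^\pm$, and a point $\eta'$ inside one of its two arcs between these points. Fix a compact subset of $\partial\X \setminus \{\gamma^\pm\}$ separating $\gamma^+$ from $\gamma^-$. The other arc meets its image under $\gamma^{-i}$ in some point $\xi_i'$. As $i \to \infty$, the only unbounded term in the cross ratio is $(\xi_i' | \gamma^-)$, so
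$$c_M(\gamma^+, \xi_i'; \gamma^-, \eta') = 2i\, l_M(\gamma) + O(1).$$
The same formula holds in $\X$. By Proposition \ref{pps_cross}, $l_M(\gamma) = \kappa\, l_\X(\gamma)$, and in particular $\kappa > 0$. After rescaling, $M$ has the same marked length spectrum as $\X/\rho(\Gamma)$. We conclude by Theorem \ref{thm_mls}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Pass to a finite cover and take $Q \subset FM$, $H$ and $\frk{d}$ as in Section \ref{sec:ext}. Let $H' \subset H$ be the compact connected normal subgroup whose Lie algebra is the sum of the center of $\frk{h}$ and of the simple ideals contained in $\frk{d}$. This Lie algebra contains $\frk{d}$. So the $\mathcal{C}^1$ connection induced on $Q/H'$ is flat, and $Q/H'$ is trivial over the simply connected sphere $S_xM$.

The restriction of $FM$ to $S_xM$ is the frame bundle of $S^m$, which therefore reduces to $H'$. By Proposition \ref{pps_sphere}, $\frk{d}$ has an ideal $\frk{s}(k, \K)$ with $\mu k \geq N$. Since $N \geq 32$ and $N \geq 4n/5$, the inequalities \eqref{eq:large} hold, and Theorem \ref{thm_general} applies.
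\end{proof}

\begin{thebibliography}{CLMS24}

\bibitem[Ada62]{Ada} J. F. Adams, \emph{Vector fields on spheres}, Ann. of Math. 75 (1962).

\bibitem[All39]{All} C. B. Allendoerfer, \emph{Rigidity for spaces of class greater than one}, Amer. J. Math. 61 (1939).

\bibitem[AH21]{AH} D. N. Arnold and K. Hu, \emph{Complexes from complexes}, Found. Comput. Math. 21 (2021).

\bibitem[Bal95]{Bal} W. Ballmann, \emph{Lectures on spaces of nonpositive curvature}, with an appendix by M. Brin, Birkh\"auser, 1995.

\bibitem[Bea25]{Bea} L.-B. Beaufort, \emph{On Kanai's conjecture for frame flows over negatively curved manifolds}, arXiv:2509.09500.

\bibitem[BFL92]{BFL} Y. Benoist, P. Foulon and F. Labourie, \emph{Flots d'Anosov \`a distributions stable et instable diff\'erentiables}, J. Amer. Math. Soc. 5 (1992).

\bibitem[BCG95]{BCG} G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995).

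\bibitem[Bri75]{Bri} M. Brin, \emph{Topology of group extensions of Anosov systems}, Math. Notes 18 (1975).

\bibitem[\v{C}C06]{CC} M. \v{C}adek and M. Crabb, \emph{$G$-structures on spheres}, Proc. London Math. Soc. 93 (2006).

\bibitem[CLMS24]{CLMS} M. Ceki\'c, T. Lefeuvre, A. Moroianu and U. Semmelmann, \emph{On the ergodicity of the frame flow on even-dimensional manifolds}, Invent. Math. 238 (2024).

\bibitem[CM10]{CM} M. Costabel and A. McIntosh, \emph{On Bogovski\u{\i} and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains}, Math. Z. 265 (2010).

\bibitem[Ham99]{Ham} U. Hamenst\"adt, \emph{Cocycles, symplectic structures and intersection}, Geom. Funct. Anal. 9 (1999).

\bibitem[Kan93]{Kan} M. Kanai, \emph{Differential-geometric studies on dynamics of geodesic and frame flows}, Japan. J. Math. 19 (1993).

\bibitem[Lef23]{Lef} T. Lefeuvre, \emph{Isometric extensions of Anosov flows via microlocal analysis}, Comm. Math. Phys. 399 (2023).

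\bibitem[Leo71]{Leo} P. Leonard, \emph{$G$-structures on spheres}, Trans. Amer. Math. Soc. 157 (1971).

\bibitem[Mos73]{Mos} G. D. Mostow, \emph{Strong rigidity of locally symmetric spaces}, Ann. of Math. Studies 78, 1973.

\bibitem[Ota92]{Ota} J.-P. Otal, \emph{Sur la g\'eom\'etrie symplectique de l'espace des g\'eod\'esiques d'une vari\'et\'e \`a courbure n\'egative}, Rev. Mat. Iberoamericana 8 (1992).

\bibitem[Pan89]{Pan} P. Pansu, \emph{M\'etriques de Carnot--Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un}, Ann. of Math. 129 (1989).

\bibitem[RS90]{RS} R. W. Richardson and P. J. Slodowy, \emph{Minimum vectors for real reductive algebraic groups}, J. London Math. Soc. 42 (1990).

\bibitem[ZZ26]{ZZ} H. Zhang and S. Zhang, \emph{Pinching and tensorial rigidity for ergodicity of frame flows}, arXiv:2608.09600.

\end{thebibliography}

\end{document}
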